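\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tA}{\widetilde A}
\newcommand{\tR}{\widetilde R}
\newcommand{\rr}{\mathsf r}
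\newcommand{\ee}{\mathsf e}
\newcommand{\Hk}{\mathsf H}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\Res}{Res}

\title{Geometric Engineering and Local Cohomology:\\ the Case of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We lift geometric engineering of $\mathrm{SU}(r)$ gauge theory from an identity of partition functions to an isomorphism of modules, for every rank and instanton number. The vanishing cycle cohomology of the moduli spaces of curves on the threefold is the local cohomology of the instanton moduli space along an attracting set. This is a case of a general theorem: for every quiver, dimension vector and generic stability condition, the vanishing cycle cohomology of twisted quasimaps from $\PP^1$ to the Nakajima variety is the local cohomology of the Coulomb branch. In rank one, this explains the exterior algebra found by Szendr\H{o}i. The proof also derives Cohen--Macaulay and vanishing theorems on the gauge theory side from compactness and duality on the threefold side.
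\end{abstract}

\section{Introduction}

Geometric engineering~\cite{KKV} relates two objects attached to a finite subgroup $\Gamma<\mathrm{SU}(2)$. One is the local Calabi--Yau threefold $X$ resolving $\cO_{\PP^1}(-1,-1)/\Gamma$. The other is gauge theory on $\C^2$ with the corresponding simply laced group. For $\Gamma=\Z/r$, the prediction is that refined curve counts on $X$ reproduce Nekrasov's partition function~\cite{Ne}, the character of the rings of functions on the Uhlenbeck spaces $\oM_{r,k}$ of $\mathrm{SU}(r)$ instantons. As an identity of series, this is understood through the refined vertex~\cite{IKV,NO}.

Szendr\H{o}i~\cite{Sz} asked how the vector spaces behind the two series are related. For $r=1$ he found a symmetric algebra on the four-dimensional side and an exterior algebra on the six-dimensional side. He suggested that a form of Koszul duality might be responsible, and called for further examples. He also asked whether purity on one side has anything to do with the vanishing of higher cohomology on the other.

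We show that the operation relating the two sides is local cohomology. For all $r$ and $k$ there is an isomorphism
\begin{equation}\label{eq:intro}
\bigoplus_d H^*(\cN_{k,d},\Phi)\;\cong\;H^{rk}_{\Attr}\big(\oM_{r,k},\cO\big)
\end{equation}
of bigraded modules over $\C[\oM_{r,k}]$. Here $\cN_{k,d}$ is the quasimap compactification of the space of curves in $X$ of degree $k$ over $\PP^1$; for $r=1$ it is a space of stable pairs. The sheaf $\Phi$ is a perverse sheaf of vanishing cycles, and $\Attr$ is the attracting set of a one-parameter group. Functions on the instanton moduli space act on the left hand side by Hecke correspondences.

The main result, Theorem~\ref{thm:main}, is more general. It holds for every quiver, with loops and multiple edges allowed, every dimension vector, every generic stability condition, and a range of twists. The Uhlenbeck space is replaced by the Coulomb branch of Braverman, Finkelberg and Nakajima~\cite{BFN1}. We do not assume that the Coulomb branch is conical or has a symplectic resolution, or that the quiver variety has isolated torus fixed points. In particular the theorem covers $\Gamma$ of types D and E, with the Coulomb branch serving as the instanton moduli space; we do not compare it with the Uhlenbeck space in those types.

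The closest earlier results are the following. Chaban~\cite{Ch} identified quasimap cohomology with local cohomology when the Coulomb branch is a surface singularity of type A, allowing any curve as domain. Botta and Tamagni~\cite{BT} constructed a Coulomb branch action on the vanishing cycle cohomology of \emph{based} quasimaps to any quiver variety. Bullimore, Ferrari and Kim~\cite{BFK} argued on physical grounds that mirror symmetry matches the graded vector spaces, for theories with isolated fixed points. Further sources are discussed where they are used.

The proof has three steps. If stability is dropped, the vanishing cycle cohomology is dual to the Coulomb branch algebra. Restriction to the stable locus is surjective, which embeds the left hand side of~\eqref{eq:intro} in the right hand side. Finally, Verdier duality on the left and Grothendieck duality on the right force this embedding to be onto.

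\section{The four-dimensional vector space}

Let $\cM_{r,k}$ be the moduli space of framed torsion-free sheaves on $\PP^2$ of rank $r$ and charge $k$, and $\oM_{r,k}$ its affinization. The $k$-instanton term $Z_{r,k}$ of the K-theoretic partition function is the torus character of $\C[\oM_{r,k}]$; see~\cite{NY}. We will describe this ring as a Coulomb branch algebra. The proof requires us to vary the quiver, so we work in general from the start.

Let $Q$ be a finite quiver with vertex set $I\sqcup\{*\}$ and arrow set $Q_1$, without loops at the framing vertex $*$. Fix positive integers $v_i$ for $i\in I$, put $v_*=1$, and set
\[
n=\sum_{i\in I}v_i,\qquad G=\prod_{i\in I}\mathrm{GL}(v_i),\qquad N=\bigoplus_{e\colon i\to j}\Hom(\C^{v_i},\C^{v_j}),\qquad F=(\C^*)^{Q_1}.
\]
The torus $F$ scales the summands of $N$. Let $W$ be the Weyl group of $G$, and
\[
S=H^*_F(\mathrm{pt})=\C[\xi_e:e\in Q_1],\qquad \tR=S[w_1,\dots,w_n],\qquad R=\tR^W=H^*_{G\times F}(\mathrm{pt}).
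\]
The indices $1,\dots,n$ are divided into blocks of sizes $v_i$. For $\lambda\in\Lambda=\Z^n$, let $|\lambda|\in\Z^I$ be the vector of block sums. The letter $\alpha$ runs over the roots $w_a-w_b$ of $G$. The letter $\chi$ runs over the weights $w_a-w_b+\xi_e$ of $N$, with multiplicity, where $w_*=0$. The elements $D=\prod\alpha$ and $\eps=\prod\chi$ of $R$ are coprime.

For a cocharacter $\nu\in\Lambda\times\Z^{Q_1}$ of $G\times F$, put
\[
\ee(\nu)=\prod_\chi\chi^{\max(0,-\chi(\nu))},\qquad \Delta(\nu)=\prod_\alpha\alpha^{\max(0,\alpha(\nu))},\qquad \delta(\nu)=\prod_{\alpha(\nu)>0}\alpha .
\]
Let $u^\nu$ be the standard basis of the group algebra of $\Lambda\times\Z^{Q_1}$ over $\Frac\tR$, and let $\rr^\nu=\ee(\nu)u^\nu$. We use a bigrading by $\Z^I\times\Z$. The variables $w_a$, $\xi_e$ have bidegree $(0,2)$, and $u^\nu$ has bidegree $(|\lambda|,\sum_\chi\chi(\nu))$ for $\nu=(\lambda,\kappa)$. The second component is called the cohomological degree. For $\rr^\nu$ it equals $\sum_\chi|\chi(\nu)|$.

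Let $\tA$ be the Coulomb branch algebra of $(G\times F,N)$, and $\tA^\circ$ that of $(G\times F,0)$. We use the following description, obtained by localization to torus fixed points.

\begin{Theorem}[{\cite[Sections 4--6]{BFN1}}]\label{thm:bfn}
The algebra $\tA$ is a finitely generated $R$-subalgebra of the $W$-invariants of this group algebra. It is contained in $\tA^\circ$ and in $\bigoplus_\nu\tR[D^{-1}]\rr^\nu$. It has a homogeneous $R$-basis
\begin{equation}\label{eq:basis}
\ell_{\nu,g}=\sum_{\tau\in W/W_\nu}\tau\Big(\frac{g\,\rr^\nu}{\Delta(\nu)}\Big)+\text{lower terms},
\end{equation}
where $\nu$ is dominant and $g$ runs through a homogeneous $R$-basis of $\tR^{W_\nu}$. The lower terms involve only those $u^{\nu'}$ for which the dominant conjugate of $\nu'$ is strictly below $\nu$ in the dominance order.
\end{Theorem}

Write $\tA=\bigoplus_\kappa L_\kappa$ according to the component $\kappa\in\Z^{Q_1}$ of $\nu$, and put $A=L_0$. The Coulomb branch of $(Q,v)$ is $\Spec(A\otimes_S\C)$, of dimension $2n$, and $\Spec A$ is a flat deformation of it.

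\begin{Theorem}[\cite{BFN2,NT}]\label{thm:nt}
Let $Q$ be the oriented cycle with vertex set $\Z/r$, together with one arrow $*\to0$, and let $v=(k,\dots,k)$. Then $A\otimes_S\C\cong\C[\oM_{r,k}]$. The cohomological grading comes from dilations of $\C^2$, and the $\Z^I$-grading from the diagonal torus of $\mathrm{SL}(2)$ and the framing torus.
\end{Theorem}

Call $\mu\in\Lambda$ \emph{minuscule} if $\mu$ or $-\mu$ lies in $\{0,1\}^n$. There are no lower terms in this case, so $A$ contains the elements
\[
O_{\mu,g}=\sum_{\tau\in W/W_\mu}\tau\Big(\frac{g\,\rr^\mu}{\delta(-\mu)}\Big),\qquad g\in\tR^{W_\mu}.
\]
The next lemma collects some consequences of Theorem~\ref{thm:bfn}. Part (1) is known from~\cite{BFN1,We}.

\begin{Lemma}\label{lem:alg}
\begin{enumerate}\itemsep=0pt
\item[$(1)$] The $O_{\mu,g}$ with $\mu\neq0$ generate $A$ over $R$.
\item[$(2)$] We have $\tA[\eps^{-1}]=\tA^\circ[\eps^{-1}]$ and $\tA[D^{-1}]=\big(\bigoplus_\nu\tR[D^{-1}]\rr^\nu\big)^W$, and $\tA$ is the intersection of these two rings. Each $L_\kappa$ is a finitely generated torsion-free $A$-module of rank one.
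\item[$(3)$] There is an $R$-algebra involution $\sigma$ of $\tA$ with $\sigma(O_{\mu,g})=O_{-\mu,g}$ and $\sigma(L_\kappa)=L_{-\kappa}$. It sends bidegree $(d,j)$ to $(-d,j)$.
\item[$(4)$] The form $\Omega=\bigwedge_a(dw_a\wedge du_a/u_a)$, of bidegree $(0,2n)$, is a section of the relative canonical module $\omega_{A/S}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\lambda\neq0$ be dominant. For $j\geq1$, let $\mu_j$ be the indicator vector of $\{a:\lambda_a\geq j\}$, and $-\mu_{-j}$ that of $\{a:\lambda_a\leq-j\}$. Discard the zero vectors. Then $\lambda=\sum\mu_j$, and no root or weight takes opposite signs on two of the $\mu_j$. Hence $\prod_jO_{\mu_j,g_j}$ has the form~\eqref{eq:basis} with $\nu=\lambda$ and $g=\pm\prod g_j$. These products span $\tR^{W_\lambda}$, because the subrings $\tR^{W_{\mu_j}}$ generate it. Now use induction on the dominance order.

(2) In both equalities one inclusion is given, and the other follows by induction from~\eqref{eq:basis}. The intersection is $\tA$ because $\tA$ is free over the factorial ring $R$, and $\eps$, $D$ are coprime. The module $L_\kappa$ is a graded component of a finitely generated graded domain, and its rank is read off after inverting $D$.

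(3) Let $2\rho$ be the sum of the positive roots. Define a $W$-equivariant involution of the group algebra over $\Frac\tR$ by
\[
\sigma(u^\nu)=(-1)^{2\rho(\nu)}\prod_\chi\chi^{\chi(\nu)}\,u^{-\nu}.
\]
Then $\sigma(\rr^\nu)=(-1)^{2\rho(\nu)}\rr^{-\nu}$ and $\sigma(O_{\mu,g})=O_{-\mu,g}$. So $\sigma$ preserves $\tA[D^{-1}]$. It also preserves $\tA[\eps^{-1}]$, which is generated over $R[\eps^{-1}]$ by the $O_{\mu,g}$ and the $u^{(0,\kappa)}$. Apply (2).

(4) Sections of a canonical module extend over closed subsets of codimension two. As $A$ is flat over $R$, we may therefore work outside codimension two in $\Spec R$. Where $\eps\neq0$, we may replace $N$ by $0$. The Coulomb branch of $(\mathrm{GL}(v),0)$ is the smooth variety of pairs consisting of a monic polynomial, with roots $w_a$, and a unit modulo this polynomial, with values $u_a$~\cite{BFM}. The form $\Omega$ is regular there, since the two Vandermonde Jacobians cancel.

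Now suppose that $D\neq0$, and that just one weight $\chi$ which is nonzero on $\Lambda$ vanishes. Pass to the \'etale cover $\Spec\tR$. Choose a basis $\mu_1,\dots,\mu_n$ of $\Lambda$ with $\chi(\mu_1)=1$ and $\chi(\mu_j)=0$ for $j>1$. By (2), the algebra is locally generated over $\tR$ by $x=u^{\mu_1}$, $y=\chi u^{-\mu_1}$ and the units $u^{\pm\mu_j}$, $j>1$. It is smooth over $S$, and $\Omega$ is regular because $d\chi\wedge dx/x=dy\wedge dx$. If no such weight vanishes, all $u_a$ are units and regularity is clear.
\end{proof}

Fix $\theta\in\Z^I$ which is \emph{generic}, meaning that $\theta\cdot v'\neq0$ whenever $0\leq v'\leq v$ and $v'\neq0$. An element of bidegree $(d,j)$ has $\theta$-degree $\theta\cdot d$. Let $I_+$ and $I_-$ be the ideals of $A$ generated by the elements of positive and of negative $\theta$-degree. Then
\[
\Attr=V(I_-)\subset\Spec A
\]
is the attracting set of the $\C^*$-action defined by $\theta$. Our four-dimensional vector space is the local cohomology module $H^n_{I_-}(L_\kappa)$.

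The following lemma is a weak form of Hikita's conjecture; see~\cite{OA} for the full statement. We give a direct proof.

\begin{Lemma}\label{lem:finite}
The ring $R/(R\cap I_-)$ is finite over $S$.
\end{Lemma}

\begin{proof}
By genericity and Lemma~\ref{lem:alg}(1), $R$ surjects onto $A/(I_++I_-)$. The ideals $I_\pm$ agree in $\theta$-degree zero, so the kernel is $R\cap I_-$. By the graded Nakayama lemma, it suffices to show that $V(I_-)$ has no point over $(w,\xi)$ when $\xi=0$ and $w\neq0$.

Let $c\neq0$ be a coordinate of $w$, and $\mu$ the indicator vector of $\{a:w_a=c\}$. No root or weight which is nonzero on $\mu$ vanishes at $(w,0)$. Let $\widehat R$ be the completion of $R$ at the image of this point. The ring $\tR\otimes_R\widehat R$ is a product of local rings indexed by the orbit $Ww$. Let $g$ be the idempotent supported on $W_\mu w$. Its translates under $W/W_\mu$ are orthogonal and have sum $1$. Hence
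\[
O_{\mu,g}\,O_{-\mu,g}=\sum_{\tau\in W/W_\mu}\tau\Big(g\,\frac{\ee(\mu)\ee(-\mu)}{\delta(\mu)\delta(-\mu)}\Big)
\]
is a unit of $\widehat R$. One of the two factors has negative $\theta$-degree, so $I_-$ generates the unit ideal of $A\otimes_R\widehat R$.
\end{proof}

For a graded $S$-module $K$, write $K^\vee$ for its graded $S$-linear dual.

\begin{Proposition}\label{prop:torsion}
We have $H^i_{I_-}(L_\kappa)=0$ for $i<n$. The module $H^n_{I_-}(L_\kappa)$ is the submodule of
\[
E=L_\kappa\otimes_RR^\vee
\]
consisting of the elements killed by a power of $I_-$. This identification raises cohomological degrees by $n+\dim G$.
\end{Proposition}

\begin{proof}
Write $R=S[c_1,\dots,c_n]$, where the $c_j$ are the elementary symmetric functions of the blocks. Their degrees add up to $n+\dim G$. By Lemma~\ref{lem:finite}, there are homogeneous monic polynomials $g_j\in S[c_j]$ lying in $I_-$. Put $J=(g_1,\dots,g_n)$. The local cohomology of $R$ along $J$ sits in degree $n$, and the residue against $dc_1\cdots dc_n$ identifies it with the $J$-power torsion of $R^\vee$. Since $L_\kappa$ is free over $R$, we get $\RG_JL_\kappa=(\Gamma_JE)[-n]$. The claims follow from $\RG_{I_-}=\RG_{I_-}\RG_J$.
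\end{proof}

\section{The six-dimensional vector space}

Fix $\kappa\in\Z^{Q_1}$. In the double of $Q$, give each arrow $e$ the degree $\kappa_e-1$, and its reverse the degree $-\kappa_e-1$. We call $\kappa$ \emph{admissible} if every oriented cycle of the double has negative total degree, and we assume this from now on. The basic case $\kappa=0$ is always admissible.

Let $\cE=(\cE_i)_{i\in I}$ be a collection of vector bundles of ranks $v_i$ on $\PP^1$. Put $\cE_*=\cO$ and
\[
N_\cE=\bigoplus_{e\colon i\to j}\mathcal Hom(\cE_i,\cE_j)\otimes\cO(\kappa_e-1).
\]
A point of $N\oplus N^*$ is \emph{stable} if some semi-invariant function, whose weight is a positive power of $\prod_i\det_i^{\theta_i}$, does not vanish on it. Since $\theta$ is generic, these points are stable representations of the doubled quiver in the sense of King. Thus $G$ acts freely on them, and a nonzero morphism between two of them is an isomorphism. The Nakajima variety is the quotient of the stable part of the zero fibre of the moment map.

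For $d\in\Z^I$, the moduli space of twisted quasimaps is
\[
\cN_d=\left\{(\cE,s,s^*)\ \middle|\ \begin{array}{l}\deg\cE_i=d_i,\quad s\in H^0(N_\cE),\quad s^*\in H^0(N_\cE^\vee\otimes\omega_{\PP^1}),\\ \text{the moment map of $(s,s^*)$ vanishes},\\ (s,s^*)\text{ is stable at a general point of }\PP^1\end{array}\right\}\Big/\sim.
\]

\begin{Example}\label{ex:mckay}
Let $Q$ be an orientation of the McKay graph of $\Gamma$, with one arrow from $*$ to the trivial representation $\rho_0$. Let $v_i=k\dim\rho_i$ and $\kappa=0$, and write $\cN_{k,d}$ for $\cN_d$.

If all $\theta_i$ are positive, a representation is stable when the framing vector generates it, and the moment map equation then forces the arrow into $*$ to vanish. The remaining arrows make $\bigoplus_i\cE_i(-1)\otimes\rho_i$ into a pure one-dimensional sheaf on $\cO_{\PP^1}(-1,-1)$ with a generically surjective section. So $\cN_{k,d}$ is a space of stable pairs on the orbifold $[\cO_{\PP^1}(-1,-1)/\Gamma]$. For trivial $\Gamma$ these are the spaces studied in~\cite{Sz}, with $d$ the Euler characteristic of the sheaf.

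In another chamber, the Nakajima variety is the Hilbert scheme of $k$ points on the minimal resolution of $\C^2/\Gamma$~\cite{Ku}. The quasimaps which are stable everywhere are then the curves in $X$ which are finite and flat of degree $k$ over $\PP^1$. For the relation of this compactification to Bryan--Steinberg pairs, see~\cite{Liu}. Our results hold in every chamber.
\end{Example}

\begin{Proposition}[cf.~\cite{CKM,Kim}]\label{prop:proper}
Each $\cN_d$ is a proper algebraic space. The number $\theta\cdot d$ is bounded below on the set of $d$ for which $\cN_d$ is nonempty.
\end{Proposition}

\begin{proof}
Let $\C^*$ act on $N\oplus N^*$ with weights the degrees of the arrows, and on $\C^2$ with weight one. The $G$-invariant functions on $N\oplus N^*$ are generated by traces of cycles, which have negative $\C^*$-weight. Hence, for the character $(c,\theta)$ of $\C^*\times G$ with $c\gg0$, the semistable locus in $\C^2\times(N\oplus N^*)$ is the product of $\C^2\setminus0$ and the stable locus. Now $\cN_d$ is a closed subspace of a space of ordinary quasimaps from $\PP^1$ to this quotient: one requires that the moment map vanish and that the $\C^2$-component define the identity of $\PP^1$. That space is proper over the affine quotient~\cite[Sections 4 and 7.2]{CKM}. On $\cN_d$, traces of cycles are sections of negative line bundles, so $\cN_d$ lies over the origin.

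Finitely many multihomogeneous semi-invariants suffice to test stability. On a point of $\cN_d$, one of them gives a nonzero section of a line bundle of degree $c'\,\theta\cdot d+c''$, where $c'>0$ and $c''$ depend only on the semi-invariant. This gives the bound.
\end{proof}

We next present $\cN_d$ as a critical locus. Let $\cB^l$ be the smooth stack of collections $\cE$ whose line bundle summands all have degrees in $[-l,l]$. For $m\gg l$, define
\begin{align*}
\cV^l&=\{(\cE,s):\cE\in\cB^l,\ s\in H^0(N_\cE(m\infty))\},\\
\cU^l&=\{(\cE,s,s^*):(\cE,s)\in\cV^l,\ s^*\in H^0(N_\cE^\vee\otimes\omega_{\PP^1}|_{m\infty})\}.
\end{align*}
These are vector bundles over $\cB^l$. A subscript $d$ denotes the component of degree $d$. Consider the $F$-invariant function
\[
f=\Res_\infty\langle s^*,s\rangle\colon\ \cU^l\to\C.
\]
The equation $\partial f/\partial s^*=0$ says that $s$ has no pole. By Serre duality, $\partial f/\partial s=0$ says that the jet $s^*$ extends to a global section, which is unique because $m\gg l$. The remaining derivative, along $\bigoplus_iH^1(\mathcal End\,\cE_i)$, is Serre dual to the moment map. Thus, for $l$ large, $\cN_d$ is an open substack of $\Crit f\subset f^{-1}(0)$. With the conventions of Appendix~\ref{app:van}, put
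\[
\Phi=\varphi_f\C[\dim\cU^l],\qquad M_d=H^*_F(\cN_d,\Phi),\qquad M=\bigoplus_dM_d.
\]
This is our six-dimensional vector space. The ring $R$ acts on it through the Chern classes of the fibre of $\cE$ at $0\in\PP^1$.

Increasing $l$ is an open embedding. To increase $m$ by one, first pull back to the vector bundle on which $s^*$ has one more Taylor coefficient. Then push forward along the closed embedding which allows $s$ one more pole. Locally, the new stack is $\cU^l\times N\times N^*$, the new function is $f$ plus the natural pairing, and the intermediate stack is $\cU^l\times0\times N^*$. By the Thom--Sebastiani theorem, this identifies the two sheaves $\Phi$ on $\Crit f$. We always use these identifications.

For $\lambda\in\Lambda\cap[-l,l]^n$, let $\cE_\lambda$ be the collection with summands $\cO(\lambda_a)$. The point $(\cE_\lambda,0,0)$ is fixed by the maximal torus of $G\times F$. Given $h\in H^*_F(\cU^l,\Phi)$, apply the map $\varphi_f\C\to\C|_{f^{-1}(0)}$, restrict to this point, and write the resulting element of $\tR$ as $\eps^mh_\lambda$. Increasing $m$ multiplies this element by the Euler class $\eps$, so $h_\lambda$ is independent of $m$. Let $L^l_{\kappa,d}\subset L_\kappa$ be the submodule of elements
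\[
\ell=\sum_\lambda\ell_\lambda u^{(\lambda,\kappa)}\qquad\text{with }|\lambda|=d\text{ and }\lambda\in[-l,l]^n.
\]
It is spanned by finitely many of the basis elements~\eqref{eq:basis}. Define
\begin{equation}\label{eq:pairing}
\langle h,\ell\rangle=\sum_\lambda h_\lambda\ell_\lambda\in\Frac R.
\end{equation}

\begin{Proposition}\label{prop:hecke}
For minuscule $\mu$ and $g\in\tR^{W_\mu}$, there are operators
\[
\Hk_{\mu,g}\colon H^*_F\big(\cU^{l+1}_{d+|\mu|},\Phi\big)\to H^*_F\big(\cU^l_d,\Phi\big),\qquad \Hk_{\mu,g}\colon M_{d+|\mu|}\to M_d,
\]
compatible with restriction, with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] We have $\langle\Hk_{\mu,g}h,\ell\rangle=\langle h,O_{\mu,g}\ell\rangle$.
\item[$(2)$] The operators $\Hk_{\mu,g}$ and $\Hk_{-\mu,g}$ between $M_{d+|\mu|}$ and $M_d$ are adjoint for the Verdier pairings, computed with the same large $l$ and $m$.
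\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\cZ$ be the stack of tuples $(\cE,\cE',s,s^*)$ as follows. The collection $\cE$ lies in $\cB^l_d$, and $\cE'$ has degree $d+|\mu|$. They satisfy $\cE\subset\cE'\subset\cE([0])$ if $\mu\geq0$, and $\cE(-[0])\subset\cE'\subset\cE$ if $\mu\leq0$. The section $s$ lies in $H^0((N_\cE\cap N_{\cE'})(m\infty))$, and $s^*$ is a jet at $\infty$ as before. This is a vector bundle over a bundle of products of Grassmannians, so it is smooth. Forgetting $\cE'$ gives a projective map $p\colon\cZ\to\cU^l$. Forgetting $\cE$ gives $q\colon\cZ\to\cU^{l+1}$, and $fp=fq$.

Let $\cE^-\subset\cE^+$ be the smaller and the larger of $\cE$, $\cE'$. In $g$, substitute the Chern roots of $\cE^+/\cE^-$ for the $w_a$ with $\mu_a\neq0$, and those of $\cE^-/\cE^+(-[0])$ for the others. This gives a class $\gamma$ on $\cZ$. We define $\Hk_{\mu,g}=p_*(\gamma\cup q^*(\,\cdot\,))$ as in Appendix~\ref{app:van}.

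At a point of $p^{-1}\Crit f\cap q^{-1}\Crit f$, the two global extensions of $s^*$ coincide as rational sections. Indeed, both are sections of $(N_\cE\cap N_{\cE'})^\vee\otimes\omega_{\PP^1}$, and they agree to order $m$ at $\infty$. So the two ends of the correspondence agree away from $0$, and one is generically stable if and only if the other is. By (A2), the operator descends to $M$. Near this locus, exchanging $\cE$ and $\cE'$ turns $(\cZ,\gamma)$ into the correspondence for $(-\mu,g)$. So (A3) gives (2).

For (1), we use (A1). The fibre of $p$ over $(\cE_\lambda,0,0)$ is a product of Grassmannians, with fixed points $\cE'=\cE_{\lambda+\mu'}$ for $\mu'\in W\mu$. At such a point, the tangent space of the fibre has Euler class $\delta(-\mu')$. The condition on $s$ defines a subbundle with quotient $N_\cE/(N_\cE\cap N_{\cE'})$, whose Euler class is $\ee(\mu')$. The localization formula gives
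\[
(\Hk_{\mu,g}h)_\lambda=\sum_{\tau\in W/W_\mu}\tau\Big(\frac{g\,\ee(\mu)}{\delta(-\mu)}\Big)\,h_{\lambda+\tau\mu},
\]
and (1) follows.
\end{proof}

\begin{Remark}
The idea of relating Coulomb branches to vanishing cycles on spaces of twisted maps from $\PP^1$ is due to Nakajima~\cite{Na}. Actions by Hecke modifications were proposed in~\cite{BDGHK} and by Okounkov, and constructed in~\cite{HKW,BT}. Our chart and operators are a finite-dimensional, unbased counterpart of the \v Cech model of~\cite{BT}. Twisted quasimaps to hypertoric varieties were related to symplectic duality in a different way in~\cite{MSY}. Throughout, $\Phi$ is the sheaf defined by the chart above; \cite{Sz} uses a chart coming from the conifold quiver.
\end{Remark}

\section{Purity and duality}

We first compute the cohomology with the stability condition dropped.

\begin{Proposition}\label{prop:ambient}
The pairing~\eqref{eq:pairing} takes values in $R$ and gives an isomorphism
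\[
H^*_F(\cU^l_d,\Phi)\cong\Hom_R(L^l_{\kappa,d},R).
\]
A class of degree $j$ corresponds to a homomorphism of degree $j-\dim G$.
\end{Proposition}

\begin{proof}
The statement on degrees follows from $\dim\cU^l_d=-\dim G+2m\dim N+\sum_\chi\chi(\lambda,\kappa)$, where $|\lambda|=d$.

Let $\cY\subset\cV^l_d$ be the locus where $s$ has no pole. Dimensional reduction identifies our cohomology group, up to shift, with the equivariant cohomology of $\cV^l_d$ with supports in $\cY$. Stratify $\cY$ by the loci $\cY_\lambda$ where $\cE\cong\cE_\lambda$, for $\lambda$ dominant. The closure of $\cY_\lambda$ meets only strata with $\lambda'\geq\lambda$. Each $\cY_\lambda$ is a vector bundle over the classifying stack of $\mathrm{Aut}\,\cE_\lambda$, so its equivariant cohomology is $\tR^{W_\lambda}$, in even degrees. The long exact sequences of the stratification therefore split. We obtain an $R$-basis of classes $h^{\lambda,g}$, with $g$ running through a basis of $\tR^{W_\lambda}$. The class $h^{\lambda,g}$ is supported on the strata $\lambda'\geq\lambda$, and along $\cY_\lambda$ it is $g$ times the Thom class.

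The normal space to $\cY_\lambda$ in $\cV^l_d$ has two parts,
\[
\bigoplus_iH^1(\mathcal End\,\cE_{\lambda,i})\qquad\text{and}\qquad H^0(N_{\cE_\lambda}(m\infty))/H^0(N_{\cE_\lambda}).
\]
Their Euler classes are $\pm\Delta(\lambda)/\delta(\lambda)$ and $\eps^m/\ee(\lambda,\kappa)$. Hence
\[
(h^{\lambda,g})_\lambda=\pm\frac{g\,\Delta(\lambda)}{\delta(\lambda)\,\ee(\lambda,\kappa)}.
\]
Comparing with~\eqref{eq:basis}, we see that $\langle h^{\lambda,g},\ell_{(\lambda',\kappa),g'}\rangle$ vanishes unless $\lambda\leq\lambda'$. For $\lambda=\lambda'$ it equals
\[
\pm\sum_{\tau\in W/W_\lambda}\tau\big(gg'/\delta(\lambda)\big).
\]
This is the equivariant Poincar\'e pairing of a partial flag variety, which is perfect over $R$. The matrix of the pairing is thus block triangular with invertible diagonal blocks. It remains to show that all its entries lie in $R$.

Restrict $h$ to the fibre $H^0(N_{\cE_\lambda}(m\infty))$ of $\cV^l$. There it is supported on the subspace $H^0(N_{\cE_\lambda})$, so $\eps^mh_\lambda$ is divisible by $\eps^m/\ee(\lambda,\kappa)$. By Theorem~\ref{thm:bfn}, $\ell_\lambda\in\ee(\lambda,\kappa)\tR[D^{-1}]$. Therefore $\langle h,\ell\rangle\in R[D^{-1}]$.

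On the other hand, the elements $\eps^mh_\lambda$ are the restrictions of a single class on the zero section $\cB^l$. By parity, this class extends to $\cB^{l'}$ for every $l'\geq l$. Since $\ell\in\tA^\circ$, Lemma~\ref{lem:alg}(1) expresses $\ell u^{(0,-\kappa)}$ as a polynomial over $R$ in the minuscule elements for $N=0$. Apply the corresponding operators of Proposition~\ref{prop:hecke} for $N=0$. This exhibits $\eps^m\langle h,\ell\rangle$ as the restriction of a cohomology class to the trivial bundle, so it lies in $R$. As $\eps$ and $D$ are coprime, $\langle h,\ell\rangle\in R$.
\end{proof}

The next result is Kirwan surjectivity for vanishing cycles. Its proof adapts the method of extending the class of the diagonal, used for ordinary cohomology in~\cite{ES,MN}.

\begin{Proposition}\label{prop:onto}
For $m\gg l\gg0$, the restriction map $H^*_F(\cU^l_d,\Phi)\to M_d$ is surjective. The same holds non-equivariantly.
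\end{Proposition}

\begin{proof}
Write $\cU=\cU^l_d$. Over $\cU\times\cU$, consider the bundle of projective spaces of lines
\[
[\psi:c]\subset\bigoplus_{i\in I}\Hom\big(\cE_i,\cE'_i(m[0])\big)\oplus\C.
\]
The points $[\psi:1]$, with $\psi$ an isomorphism between the two objects of $\cU$, form a locally closed substack isomorphic to $\cU$. Let $\cZ$ be its closure, with projections $p,q\colon\cZ\to\cU$. Then $(p,q)$ is projective and $fp=fq$. At every point of $\cZ$, the map $\psi$ has no pole, and $(\psi,c)$ intertwines the sections $s$ and the jets $s^*$, with $c$ acting at the vertex $*$. This holds because all these conditions are closed.

Consider a point of $\cZ$ over $\cN_d\times\cN_d$. The jets now extend to global sections. Since $m\gg l$, the pair $(\psi,c)$ intertwines these global sections too. At a general point of $\PP^1$ it is a nonzero morphism of stable representations, hence an isomorphism. So $c\neq0$, and each $\psi_i$ is a generically invertible map between bundles of equal degree, hence invertible. Thus, over $\cN_d\times\cN_d$, the stack $\cZ$ has no points outside its open part $\cU$.

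The fundamental class of $\cZ$ is a morphism $q^*\C\to p^!\C$. By (A2), it gives a cohomological correspondence from $\Phi$ to itself on $\cZ^c=p^{-1}\Crit f\cap q^{-1}\Crit f$. Restrict it to the open part $\cZ^c\cap q^{-1}\cN_d$. This part is proper and representable over $\Crit f$ via $p$, because $\cN_d$ is a proper algebraic space. We obtain a map $M_d\to H^*_F(\cU,\Phi)$. Its composite with restriction to $\cN_d$ is computed on $p^{-1}\cN_d\cap q^{-1}\cN_d$. Near this set, the correspondence is the identity correspondence of $\cU$. So the composite is the identity. The argument is the same without $F$.
\end{proof}

\begin{Corollary}\label{cor:pure}
The group $H^j(\cN_d,\Phi)$ vanishes unless $j\equiv\dim\cU^l_d\pmod 2$, and its mixed Hodge structure is pure and of Tate type. The $S$-module $M_d$ is free of finite rank, with $M_d\otimes_S\C=H^*(\cN_d,\Phi)$.
\end{Corollary}

\begin{proof}
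The stratification above shows that $H^i_\cY(\cV^l_d)$ vanishes for odd $i$ and has Hodge type $(i/2,i/2)$ for even $i$. Dimensional reduction and restriction respect mixed Hodge structures, so Proposition~\ref{prop:onto} gives the first claim. By parity, the spectral sequence computing equivariant cohomology degenerates.
\end{proof}

Purity for proper critical loci of homogeneous functions on quasiprojective varieties is a theorem of~\cite{DMSS}. Only the parity statement is needed below.

\begin{Corollary}\label{cor:embed}
The module $T'=\bigoplus_dM_d^\vee$ is naturally an $A$-submodule of $T=H^n_{I_-}(L_\kappa)$, on which $O_{\mu,g}$ acts by the transpose of $\Hk_{\mu,g}$. A functional of degree $j$ on $M_d$ has bidegree $(d,j-n)$ in $T$.
\end{Corollary}

\begin{proof}
Dualizing Propositions~\ref{prop:ambient} and~\ref{prop:onto} over $S$ gives embeddings
\[
M_d^\vee\hookrightarrow L^l_{\kappa,d}\otimes_RR^\vee\subset E.
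\]
They are independent of $l$ and $m$, and raise degrees by $\dim G$. By Proposition~\ref{prop:hecke}(1), the transpose of $\Hk_{\mu,g}$ is multiplication by $O_{\mu,g}$. So $T'$ is an $A$-submodule, by Lemma~\ref{lem:alg}(1). Its $\theta$-degrees are bounded below by Proposition~\ref{prop:proper}. Hence each of its elements is killed by a power of $I_-$, and Proposition~\ref{prop:torsion} applies.
\end{proof}

In particular the operators $\Hk_{\mu,g}$ on $M$ do not depend on $l$ and $m$. A single chart covers only finitely many degrees $d$, so a short argument is needed to assemble the Verdier pairings.

\begin{Lemma}\label{lem:form}
There are perfect $S$-bilinear forms of degree zero on all the $M_d$, for which $\Hk_{\mu,g}$ and $\Hk_{-\mu,g}$ are adjoint for all $\mu$ and $g$.
\end{Lemma}

\begin{proof}
For a finite set $\Theta\subset\Z^I$, let $V_\Theta$ be the space of collections of degree zero forms on the $M_d$, $d\in\Theta$, which satisfy the adjointness relations among these degrees. It is a finite-dimensional complex vector space, in which perfectness is a Zariski open condition. It contains a perfect collection, by Propositions~\ref{prop:proper} and~\ref{prop:hecke}(2) and the freeness of the $M_d$. The images of $V_{\Theta'}\to V_\Theta$ stabilize as $\Theta'$ grows. The stable images contain perfect collections and form a countable inverse system with surjective maps. As $\C$ is uncountable, a very general element of the inverse limit is perfect in every degree.
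\end{proof}

\section{Comparing the vector spaces}

We can now state the main result of the paper.

\begin{Theorem}\label{thm:main}
Let $Q$ and $v$ be arbitrary, $\theta$ generic and $\kappa$ admissible.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] The $A$-module $L_\kappa$ is maximal Cohen--Macaulay, and $H^i_{\Attr}(L_\kappa)=0$ for $i\neq n$.
\item[$(2)$] The natural embedding $\bigoplus_dM_d^\vee\to H^n_{\Attr}(L_\kappa)$ is an isomorphism. Consequently there is an isomorphism of $A$-modules
\[
\bigoplus_dH^*_F(\cN_d,\Phi)\;\cong\;H^n_{\Attr}(L_\kappa),
\]
where $O_{\mu,g}$ acts on the left by $\Hk_{-\mu,g}$. It maps $H^j_F(\cN_d,\Phi)$ onto the part of bidegree $(d,j-n)$.
\end{enumerate}
The same holds for non-equivariant cohomology, with $A\otimes_S\C$ and $L_\kappa\otimes_S\C$ in place of $A$ and $L_\kappa$.
\end{Theorem}

\begin{proof}
It suffices to prove (1) and the equality $T'=T$. The rest of (2) then follows from Lemma~\ref{lem:form}. The non-equivariant statements follow by derived base change along $S\to\C$, since $L_\kappa$ and $T'$ are free over $S$.

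In Steps 1--3 we assume that \emph{there are at least $2v_i$ arrows $*\to i$ for every $i\in I$}. Step 4 removes this assumption.

\smallskip
\emph{Step 1: two morphisms.} If a minuscule $\mu\neq0$ has $k_i$ nonzero entries in block $i$, the cohomological degree of $O_{\mu,1}$ is
\[
\sum_\chi|\chi(\mu)|-2\sum_ik_i(v_i-k_i)\;\geq\;2\sum_ik_i^2\;>\;0.
\]
So $A$ is positively graded, and Appendix~\ref{app:loc} applies. We use its notation $\RG_\pm$ and $\DD$. Every endomorphism of $L_{\pm\kappa}$ of bidegree zero is a scalar: it has an eigenvector in some finite-dimensional graded piece, and the module is torsion-free of rank one.

By Proposition~\ref{prop:torsion} and Corollary~\ref{cor:embed}, there is a morphism $\iota\colon T'[-n]\to\RG_-L_\kappa$ which on $H^n$ is the inclusion $T'\subset T$. Let $\sigma T'$ be $T'$ with the action twisted by $\sigma$ and the $\Z^I$-grading reversed. Applying $\sigma$ gives $\sigma\iota\colon\sigma T'[-n]\to\RG_+L_{-\kappa}$.

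Lemma~\ref{lem:form} gives an isomorphism of $A$-modules $(T')^\vee=M\to\sigma T'$. A class in $H^j_F(\cN_d,\Phi)$ has bidegree $(-d,j+n)$ in the source, and its image has bidegree $(-d,j-n)$. Using Proposition~\ref{prop:loc}(1), form the composite
\begin{equation}\label{eq:composite}
\RG_+\DD L_\kappa\cong(\RG_-L_\kappa)^\vee[-2n]\xrightarrow{\ \iota^\vee\ }(T')^\vee[-n]\cong\sigma T'[-n]\xrightarrow{\ \sigma\iota\ }\RG_+L_{-\kappa}.
\end{equation}
By Proposition~\ref{prop:loc}(2), it equals $\RG_+(\beta)$ for a morphism
\[
\beta\colon\DD L_\kappa\to L_{-\kappa}\qquad\text{of bidegree }(0,-2n).
\]
In the other direction, $\DD L_\kappa$ has no cohomology in negative degrees, and its $H^0$ is $\Hom_A(L_\kappa,\omega_{A/S})$. By Lemma~\ref{lem:alg}(4), the formula $\ell'\mapsto(\ell\mapsto\ell\ell'\Omega)$ defines a morphism
\[
\beta'\colon L_{-\kappa}\to\DD L_\kappa\qquad\text{of bidegree }(0,2n).
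\]
So $\beta\beta'$ is a scalar. To see that it is nonzero, we localize at a suitable prime of $R$.

\smallskip
\emph{Step 2: a fixed point.} For each index $a$, choose an arrow $e(a)$ from $*$ to the vertex containing $a$, with all these arrows distinct. Put $\chi_a=w_a+\xi_{e(a)}$. Let $\tilde\fp\subset\tR$ be the ideal generated by the $\chi_a$, and $\fp=\tilde\fp\cap R$. Then $\fp\cap S=0$. No root lies in $\tilde\fp$, and the $\chi_a$ are the only weights which do.

We claim that $\beta'_\fp$ is an isomorphism. This can be checked after the faithfully flat extension $R_\fp\to\tR_{\tilde\fp}$, which is a localization of an \'etale map. By Lemma~\ref{lem:alg}(2), the algebra $A$ then becomes a localization of the polynomial ring $S[x_a,y_a]$, where $x_a=u_a$ and $y_a=\chi_au_a^{-1}$. Its relative canonical module is generated by $\Omega$. The modules $L_{\pm\kappa}$ become free, with mutually inverse generators $u^{\pm(\lambda,\kappa)}$, where $\lambda_a=-\kappa_{e(a)}$. This proves the claim.

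We also claim that $T'_\fp\neq0$. Define a quasimap $P$ as follows. If $a$ belongs to a vertex with $\theta_i>0$, let the $a$-th summand of $\cE$ be $\cO(1-\kappa_{e(a)})$, and let the component of $s$ of weight $\chi_a$ be $1\in H^0(\cO)$. If $\theta_i<0$, let the summand be $\cO(-1-\kappa_{e(a)})$, and let the component of $s^*$ of weight $-\chi_a$ be $1$. Set all other components to zero. The moment map vanishes, and a product of powers of determinants shows that $P$ is stable at every point of $\PP^1$. So $P$ lies in some $\cN_d$. It is fixed by $F$, which acts on $\cE$ with weights $w_a=-\xi_{e(a)}$.

The Zariski tangent space of $\cN_d$ at $P$ is the space of sections of a bundle whose fibres are tangent spaces of the Nakajima variety. These have $F$-character $N+N^*-2\,\mathrm{Lie}\,G$, in which the zero weight has multiplicity $2n-2n=0$. So $P$ is an isolated fixed point of $\cN_d$, and a nondegenerate critical point of the restriction of $f$ to the fixed locus. The Milnor fibre of $f$ at $P$ has the same Euler characteristic as its fixed locus under the compact torus of $F$. Therefore the stalk $\Phi_P$ has Euler characteristic $\pm1$, and
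\[
H^*_F(P,\Phi_P)\otimes_S\Frac S\neq0.
\]
By the localization theorem, this is a direct summand of the $R$-module $M_d\otimes_S\Frac S$, and $R$ acts on it through $R/\fp$. So $(M_d)_\fp\neq0$, and the same holds for its dual.

\smallskip
\emph{Step 3: conclusion in the special case.} After tensoring over $S$ with $\Frac S$, the map induced by $\iota^\vee$ on $H^n$ in~\eqref{eq:composite} is the transpose of $T'\subset T$, so it is surjective. The map $\sigma\iota$ is injective on $H^n$. Since $\fp\cap S=0$, the localization of $H^n\RG_+(\beta)$ at $\fp$ therefore has image $\sigma T'_\fp\neq0$. Thus $\beta_\fp\neq0$. As $\beta'_\fp$ is invertible, the scalar $\beta\beta'$ is nonzero.

It follows that a multiple of $\beta'\beta$ is a nonzero idempotent endomorphism of $\DD L_\kappa$. Since $\DD$ is an anti-equivalence, the endomorphisms of $\DD L_\kappa$ of bidegree zero are scalars. So $\beta$ and $\beta'$ are isomorphisms. In particular $\DD L_\kappa$ is concentrated in degree zero, which means that $L_\kappa$ is maximal Cohen--Macaulay. Moreover,~\eqref{eq:composite} is an isomorphism, so $\sigma\iota$ is surjective on all cohomology groups. Hence so is $\iota$. This proves the vanishing in (1) and the equality $T'=T$.

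\smallskip
\emph{Step 4: the general case.} Enlarge $Q$ to $\hat Q$ by adding $2v_i$ arrows $*\to i$ for each $i$. Objects attached to $\hat Q$ carry a hat. Since all cycles in the double of $Q$ have negative degree, there are integers $\pi_i$, with $\pi_*=0$, such that every arrow $i\to j$ of the double has degree at most $\pi_j-\pi_i$. One can take the maximal degree of a path ending at the vertex, shifted by a constant. Give the new arrows into $i$ the twist $\pi_i$. They and their reverses satisfy the same inequality strictly, so the extended twist is admissible. Steps 1--3 apply to $\hat Q$.

Let $\xi'$ denote the new equivariant parameters, and $\eta\in\hat R=R[\xi']$ the product of the new weights. Put $R^\dagger=\hat R[\eta^{-1}]$. This ring is faithfully flat over $R$, since one coefficient of $\eta$ as a polynomial in $\xi'$ equals $1$. By Lemma~\ref{lem:alg}(2), after suppressing the new components of the twist in the monomials $u^\nu$,
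\[
\hat A[\eta^{-1}]=A\otimes_RR^\dagger,\qquad\hat L_{\hat\kappa}[\eta^{-1}]=L_\kappa\otimes_RR^\dagger.
\]
These equalities respect the $\Z^I$-gradings, and hence the ideals $I_-$. So (1) follows by faithfully flat descent. They also give an embedding $E\otimes_RR^\dagger\subset\hat E[\eta^{-1}]$.

The stack $\hat\cU^l$ is a vector bundle over $\cU^l$. Let $i$ be the zero section and $j$ the inclusion of its complement. We have $\hat fi=f$ and $i^{-1}\hat\cN_d=\cN_d$. The Euler class of this bundle divides a power of $\eta$. Indeed, the bundle of new sections $s$ is a subbundle of a bundle of jets of high order, and the jet bundles have Euler classes which are powers of $\eta$ up to sign. The Euler class vanishes away from the zero section. So a power of $\eta$ acts by zero on $j_!\C$, and therefore on $\varphi_{\hat f}j_!\C$.

Apply $\varphi_{\hat f}$ to the triangle $j_!\C\to\C\to i_*\C$. We find that the kernel and cokernel of
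\[
i^*\colon\hat M_d\to M_d[\xi']
\]
are killed by a power of $\eta$. The same then holds for its transpose $M_d^\vee[\xi']\to\hat M_d^\vee$. For a class $h$ on $\hat\cU^l$, the definitions give $(i^*h)_\lambda=\eta^mh_\lambda$. So inside $\hat E[\eta^{-1}]$ this transpose is multiplication by $\eta^m$, and
\[
T'\otimes_RR^\dagger=\hat T'[\eta^{-1}]=\hat T[\eta^{-1}].
\]
The right hand side is the whole $I_-$-power torsion of $\hat E[\eta^{-1}]$, so it contains $T\otimes_RR^\dagger$. By faithful flatness, $T'=T$.
\end{proof}

Taking characters gives the equality of the twisted index on the sphere with the Hilbert series of the Coulomb branch, proposed in~\cite{CK}.

\begin{Corollary}\label{cor:char}
Suppose that $A$ is positively graded, and let $Z(z,t)$ be the bigraded Hilbert series of $L_\kappa\otimes_S\C$, viewed as a rational function. Then
\[
\sum_{d,j}\dim H^j(\cN_d,\Phi)\,z^dt^j=(-t)^n\,Z(z,t),
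\]
where the right hand side is expanded in increasing $\theta$-degree. In particular, the left hand side is the expansion of a rational function which does not depend on $\theta$.
\end{Corollary}

\begin{proof}
Take a finite free resolution of $L_\kappa\otimes_S\C$ over the polynomial ring $B\otimes_S\C$ of Appendix~\ref{app:loc}. On the character of a free module, $\RG_-$ replaces each factor $(1-y)^{-1}$ by the series $-y^{-1}(1-y^{-1})^{-1}$. This is the same rational function, expanded in increasing $\theta$-degree. Now apply Theorem~\ref{thm:main}.
\end{proof}

Combining the theorem with Theorem~\ref{thm:nt} and Example~\ref{ex:mckay} gives geometric engineering in every rank.

\begin{Corollary}\label{cor:eng}
Let $\Gamma=\Z/r$. For all $r,k\geq1$ and every generic $\theta$, there is an isomorphism of $\C[\oM_{r,k}]$-modules
\[
\bigoplus_dH^*(\cN_{k,d},\Phi)\cong H^{rk}_{\Attr}\big(\oM_{r,k},\cO\big)
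\]
taking $H^j(\cN_{k,d},\Phi)$ to bidegree $(d,j-rk)$. It is unique up to a scalar. The character of the left hand side is the expansion of $(-t)^{rk}Z_{r,k}$.
\end{Corollary}

\begin{proof}
In the notation of Step 1, the degree of $O_{\mu,1}$ is $k_0+\sum_i(k_i-k_{i+1})^2$, which is positive for $\mu\neq0$. So Corollary~\ref{cor:char} applies. The proof of Proposition~\ref{prop:loc}(2) works equally for $A\otimes_S\C$. It shows that the bidegree zero endomorphisms of the right hand side are those of the ring itself, namely the scalars.
\end{proof}

\begin{Example}
Let $r=1$ and $\theta>0$. Then $\oM_{1,k}=S^k\C^2$, with coordinates $x_a$, $y_a$ satisfying $x_ay_a=w_a$, and $\Attr$ is the locus where all $y_a$ vanish. The local cohomology of $\C^2$ along $y=0$ is $\C[x,y^{\pm1}]/\C[x,y]$, placed in the \emph{odd} degree $1$. Write $y^{-j-1}=\bar y^j/j!$, so that this space becomes $\C[x,\bar y]$, with $y$ acting as $\partial/\partial\bar y$. Taking $S_k$-invariants in the K\"unneth formula, with its Koszul signs, gives
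\[
\bigoplus_dH^*(\cN_{k,d},\Phi)\cong\textstyle\bigwedge^k\C[x,\bar y].
\]
This is the exterior space of~\cite[Theorem 5.1]{Sz}. The class $c_1(\cE|_0)=\sum_ax_ay_a$ acts as $x\,\partial/\partial\bar y$, the raising operator of the standard $\mathfrak{sl}(2)$-action. The exchange of symmetric and exterior algebras, and the inversion of the partition function observed in~\cite{Sz}, both come from the shift by one in local cohomology.
\end{Example}

\begin{Example}
Let $r=2$, so that $X$ is local $\PP^1\times\PP^1$, and let $k=1$ and $\theta_0,\theta_1>0$. A quasimap consists of a nonzero section of $\cO(d_0-1)$ and a nonzero pair of sections of $\cO(d_1-d_0-1)$, each up to scale. Thus
\[
\cN_{1,d}=\PP^{d_0-1}\times\PP^{2(d_1-d_0)-1}.
\]
On the other side, $\oM_{2,1}=\C^2\times\C^2/\{\pm1\}$. The first factor contributes $\C[x,\bar y]$, the sum of the cohomologies of all projective spaces. The second contributes the odd part of this space, the sum over projective spaces of odd dimension.
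\end{Example}

\begin{Remark}
We return to the question in~\cite{Sz} about the absence of cancellation on the two sides. Part (1) of Theorem~\ref{thm:main} concerns only the four-dimensional side, and we deduced it from properness, parity and Verdier duality on the six-dimensional side. For $\kappa=0$, the Cohen--Macaulay property was already known from Bellamy's theorem~\cite{Be}, which we did not use.

For other twists it gives a vanishing theorem. Suppose that $L_\kappa\otimes_S\C=H^0(\cM,\mathcal L)$ for a nef line bundle $\mathcal L$ on a projective symplectic resolution $\cM$ of the Coulomb branch; see~\cite{BFN3} for such identifications. Then $\mathcal L$ has no higher cohomology, by Kawamata--Viehweg vanishing. Grothendieck duality identifies $\RG(\cM,\mathcal L^{-1})$ with the derived dual of $H^0(\cM,\mathcal L)$. So for admissible $\kappa$, the \emph{negative} line bundle $\mathcal L^{-1}$ has no higher cohomology either. For the quiver of Theorem~\ref{thm:nt}, admissibility means that the sum of the $\kappa_e$ around the cycle has absolute value less than $r$.
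\end{Remark}

\appendix

\section{Correspondences and vanishing cycles}\label{app:van}

We work with constructible complexes of $\C$-vector spaces on quotient stacks of finite type, $F$-equivariantly where indicated. The functor $\varphi_f$ is normalized to preserve perversity, so there is a natural map $\varphi_fK\to K|_{f^{-1}(0)}$. We use the standard facts that $\varphi_f$ commutes with smooth pullback, proper pushforward and Verdier duality, compatibly with one another~\cite{KS,Ma}. For any morphism $p$, there are natural maps $p^*\varphi_f\to\varphi_{fp}p^*$ and $\varphi_{fp}p^!\to p^!\varphi_f$, which are exchanged by duality. On a smooth stack, $\varphi_f\C$ is supported on $\Crit f$.

\emph{Dimensional reduction} is the following statement, the Verdier dual of~\cite[Theorem A.1]{Da}. Let $\pi\colon\cU\to\cV$ be a vector bundle over a smooth base. Let $f$ be linear on the fibres, and let $\cY\subset\cV$ be the locus over which $f$ vanishes identically. Then the natural map $\RG_{\pi^{-1}\cY}\C\to\varphi_f\C$ induces an isomorphism
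\[
H^*_\cY(\cV)\cong H^*(\cU,\varphi_f\C).
\]
Its composite with $\varphi_f\C\to\C|_{f^{-1}(0)}$ and restriction to the zero section is the map which forgets supports.

Now let $p,q$ be morphisms from a stack $\cZ$ to smooth stacks carrying functions $f$, with $fp=fq$. A morphism $c\colon q^*\C\to p^!\C[j]$ induces a cohomological correspondence
\[
\varphi(c)\colon\ q^*\varphi_f\C\to\varphi_{fq}q^*\C\to\varphi_{fp}p^!\C[j]\to p^!\varphi_f\C[j].
\]
If $p$ is proper and representable, it defines an operator on vanishing cycle cohomology. If $\cZ$ is smooth and $c$ is the fundamental class multiplied by an even class $\gamma$, we write this operator as $p_*(\gamma\cup q^*(\,\cdot\,))$. We use three properties.

\begin{enumerate}
\item[(A1)] The map $\varphi_f\C\to\C|_{f^{-1}(0)}$ intertwines this operator with the operator that $c$ defines on the ordinary cohomology of the zero fibres. This holds because the map is natural and compatible with proper pushforward.

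\item[(A2)] The morphism $\varphi(c)$ is equivalent to a cohomological correspondence on
\[
\cZ^c=p^{-1}\Crit f\cap q^{-1}\Crit f
\]
between the critical loci, and is determined by $c$ near $\cZ^c$. Indeed, if $i$ is the inclusion of a closed set containing the intersection of the supports of $K$ and $K'$, then $\Hom(K,K')=\Hom(i^*K,i^!K')$ by adjunction. In particular, suppose that open subsets $\cN$, $\cN'$ of the critical loci satisfy $p^{-1}\cN=q^{-1}\cN'$ in $\cZ^c$. Then the operator induces a map $H^*(\cN',\varphi_f\C)\to H^*(\cN,\varphi_f\C)$, compatible with restriction.

\item[(A3)] If $\cZ$ is smooth, the correspondences given by $(p,q,\gamma)$ and $(q,p,\gamma)$ are Verdier dual. Hence so are their images under $\varphi$. If $\cN$ and $\cN'$ are proper, the two operators are therefore adjoint. We take the pairings on the unshifted complexes $\varphi_f\C$, for which all shifts involved are even, so no signs arise.
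\end{enumerate}

\section{A local cohomology computation}\label{app:loc}

We prove the duality used in Step 1. Closely related statements for graded rings appear in~\cite{Ye}.

Assume that $A$ is positively graded, that is, generated over $\C$ by elements of positive cohomological degree. Choose finitely many homogeneous $O_{\mu,g}$ with $\mu\neq0$ which generate $A$ over $R$. Call them $x_1,\dots,x_a$ if their $\theta$-degree is positive, and $y_1,\dots,y_b$ if it is negative. Then $I_+=(x)$ and $I_-=(y)$. By Lemma~\ref{lem:finite} and the graded Nakayama lemma, $A$ is a finite module over the bigraded polynomial ring $B=S[x,y]$.

Put $\omega_B^\bullet=\omega_{B/S}[a+b]$ and $\omega^\bullet_A=\RHom_B(A,\omega_B^\bullet)$. This is the relative dualizing complex of $A$. Its lowest cohomology is $\omega_{A/S}$, in degree $-2n$. Since $S$ is regular, the functor
\[
\DD K=\RHom_A(K,\omega_A^\bullet)[-2n]
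\]
is an anti-equivalence of the bounded derived category of finitely generated bigraded $A$-modules. Write $\RG_\pm=\RG_{I_\pm}$. For complexes, $(\,\cdot\,)^\vee$ denotes the derived graded $S$-dual.

\begin{Proposition}\label{prop:loc}
Let $K$ and $K'$ be objects of this category.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] In each degree $d\in\Z^I$, the complex $\RG_-K$ is perfect over $S$. There is a natural isomorphism $\RG_+\DD K\cong(\RG_-K)^\vee[-2n]$ in the derived category of bigraded $A$-modules.
\item[$(2)$] The map $\Hom(K,K')\to\Hom(\RG_+K,\RG_+K')$ is bijective in every bidegree.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Evaluation, trace and residue give a pairing
\[
\RG_-K\otimes^{\mathrm L}_A\RG_+\DD K[2n]\to\RG_{(x,y)}\omega_A^\bullet\to\RG_{(x,y)}\omega_B^\bullet\to S,
\]
and hence the required morphism. Both assertions can be checked over $B$, where $\DD K[2n]=\RHom_B(K,\omega_B^\bullet)$. Using a finite free resolution, we may take $K=B$. The pairing is then the residue pairing between
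\[
(y_1\cdots y_b)^{-1}S[x,y^{-1}]\qquad\text{and}\qquad(x_1\cdots x_a)^{-1}S[x^{-1},y]\,dx\,dy .
\]
The monomials form dual bases. There are finitely many in each degree $d$, because all $x_i$ and $y_j^{-1}$ have positive $\theta$-degree.

(2) By adjunction, $\Hom(\RG_+K,\RG_+K')=\Hom(\RG_+K,K')$. The cone of $\RG_+K\to K$ is a finite extension of shifts of localizations $K[x^{-1}]$, where $x$ is a nonempty product of the $x_i$. So it suffices to show that the graded complex $\RHom(K[x^{-1}],K')$ vanishes. Its part of cohomological degree $j$ is the homotopy limit over $i$, under multiplication by $x$, of parts of $\RHom(K,K')$ of cohomological degree $j-i\deg x$. Each $\mathrm{Ext}$ module of $K$ and $K'$ is finitely generated, so it vanishes in sufficiently negative degrees. Since $\deg x>0$, the limit is zero.
\end{proof}

\begin{thebibliography}{99}\small\itemsep=0pt

\bibitem{Be} Bellamy G., Coulomb branches have symplectic singularities, \emph{Lett. Math. Phys.} \textbf{113} (2023).

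\bibitem{BFM} Bezrukavnikov R., Finkelberg M., Mirkovi\'c I., Equivariant homology and K-theory of affine Grassmannians and Toda lattices, \emph{Compos. Math.} \textbf{141} (2005).

\bibitem{BT} Botta T.M., Tamagni S., Quasimap critical cohomology, Coulomb branches, and quantum groups, arXiv:2608.29400.

\bibitem{BFN1} Braverman A., Finkelberg M., Nakajima H., Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II, \emph{Adv. Theor. Math. Phys.} \textbf{22} (2018).

\bibitem{BFN2} Braverman A., Finkelberg M., Nakajima H., Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian, \emph{Adv. Theor. Math. Phys.} \textbf{23} (2019), arXiv:1604.03625.

\bibitem{BFN3} Braverman A., Finkelberg M., Nakajima H., Line bundles on Coulomb branches, arXiv:1805.11826.

\bibitem{BDGHK} Bullimore M., Dimofte T., Gaiotto D., Hilburn J., Kim H.-C., Vortices and Vermas, \emph{Adv. Theor. Math. Phys.} \textbf{22} (2018).

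\bibitem{BFK} Bullimore M., Ferrari A., Kim H., Supersymmetric ground states of 3d $\mathcal N=4$ gauge theories on a Riemann surface, arXiv:2105.08783.

\bibitem{Ch} Chaban I., Symplectic duality for the constant term of the geometric Eisenstein series, arXiv:2606.20277.

\bibitem{CKM} Ciocan-Fontanine I., Kim B., Maulik D., Stable quasimaps to GIT quotients, \emph{J. Geom. Phys.} \textbf{75} (2014), arXiv:1106.3724.

\bibitem{CK} Closset C., Kim H., Comments on twisted indices in 3d supersymmetric gauge theories, \emph{J. High Energy Phys.} (2016), no.~8.

\bibitem{Da} Davison B., The critical CoHA of a quiver with potential, \emph{Q. J. Math.} \textbf{68} (2017).

\bibitem{DMSS} Davison B., Maulik D., Sch\"urmann J., Szendr\H{o}i B., Purity for graded potentials and quantum cluster positivity, \emph{Compos. Math.} \textbf{151} (2015).

\bibitem{ES} Ellingsrud G., Str{\o}mme S.A., Towards the Chow ring of the Hilbert scheme of $\PP^2$, \emph{J. Reine Angew. Math.} \textbf{441} (1993).

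\bibitem{HKW} Hilburn J., Kamnitzer J., Weekes A., BFN Springer theory, arXiv:2004.14998.

\bibitem{IKV} Iqbal A., Koz\c{c}az C., Vafa C., The refined topological vertex, \emph{J. High Energy Phys.} (2009), no.~10.

\bibitem{KS} Kashiwara M., Schapira P., \emph{Sheaves on manifolds}, Springer, Berlin, 1990.

\bibitem{KKV} Katz S., Klemm A., Vafa C., Geometric engineering of quantum field theories, \emph{Nuclear Phys. B} \textbf{497} (1997).

\bibitem{Kim} Kim B., Stable quasimaps to holomorphic symplectic quotients, arXiv:1005.4125.

\bibitem{Ku} Kuznetsov A., Quiver varieties and Hilbert schemes, \emph{Mosc. Math. J.} \textbf{7} (2007).

\bibitem{Liu} Liu H., Quasimaps and stable pairs, arXiv:2006.14695.

\bibitem{Ma} Massey D.B., Natural commuting of vanishing cycles and the Verdier dual, \emph{Pacific J. Math.} \textbf{284} (2016).

\bibitem{MSY} McBreen M., Sheshmani A., Yau S.-T., Twisted quasimaps and symplectic duality for hypertoric spaces, arXiv:2004.04508.

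\bibitem{MN} McGerty K., Nevins T., Kirwan surjectivity for quiver varieties, \emph{Invent. Math.} \textbf{212} (2018).

\bibitem{Na} Nakajima H., Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, I, \emph{Adv. Theor. Math. Phys.} \textbf{20} (2016).

\bibitem{NT} Nakajima H., Takayama Y., Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$, \emph{Selecta Math.} \textbf{23} (2017), arXiv:1606.02002.

\bibitem{NY} Nakajima H., Yoshioka K., Instanton counting on blowup. I. 4-dimensional pure gauge theory, \emph{Invent. Math.} \textbf{162} (2005).

\bibitem{Ne} Nekrasov N., Seiberg--Witten prepotential from instanton counting, \emph{Adv. Theor. Math. Phys.} \textbf{7} (2003).

\bibitem{NO} Nekrasov N., Okounkov A., Membranes and sheaves, \emph{Algebr. Geom.} \textbf{3} (2016).

\bibitem{OA} OpenAI, The equivariant cohomological Hikita conjecture for arbitrary quivers, preprint, 2026, github.com/openai/math.

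\bibitem{Sz} Szendr\H{o}i B., Nekrasov's partition function and refined Donaldson--Thomas theory: the rank one case, \emph{SIGMA} \textbf{8} (2012), 088.

\bibitem{We} Weekes A., Generators for Coulomb branches of quiver gauge theories, arXiv:1903.07734.

\bibitem{Ye} Yeung W.-K., Grothendieck duality and Greenlees--May duality on graded rings, preprint, 2020.

\end{thebibliography}
\end{document}
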